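\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Gbf}{\mathbf{G}}
\newcommand{\Hbf}{\mathbf{H}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\hfrak}{\mathfrak{h}}
\newcommand{\lfrak}{\mathfrak{l}}
\newcommand{\qfrak}{\mathfrak{q}}
\newcommand{\bsh}{\backslash}
\newcommand{\NRL}{\mathrm{NRL}}
\DeclareMathOperator{\ord}{ord}
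\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Generic rigidity beyond products and Shimura varieties]{Generic rigidity of moduli spaces beyond products and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a normal quasi-projective variety, for instance a moduli space of polarized manifolds, carrying a polarized $\Zbb$-VHS with generically finite period map. We prove that the non-rigid morphisms into $M$ are not Zariski dense, unless $M$ is swept out by an algebraic family of products of curves, or a finite \'etale cover of $M$ is a Shimura variety of rank at least $2$ up to codimension two. Nothing is assumed on the Mumford--Tate group or on the period domain. It follows that the conjecture of Chen, Hu, Sun and Zuo on the Zariski closure of the non-rigid locus holds whenever the period map is quasi-finite. As applications we obtain generic rigidity for smooth hypersurfaces of every degree $\geq 3$, for K3 surfaces with an ample polarization, and for curves of compact type of every genus $\geq 3$.
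\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The finiteness theorem of Parshin and Arakelov for families of curves rests on two facts. The non-isotrivial families over a given base form a bounded set, and none of them deforms while the base is kept fixed. The second fact is false for fibres of higher dimension, so one wants to know where the deformable families lie in the moduli space $M$.

Following Chen, Hu, Sun and Zuo \cite{CHSZ}, call a morphism $U\to M$ with $\dim U>0$ \emph{non-rigid} if it extends to a morphism $U\times U'\to M$, with $\dim U'>0$, which is generically finite onto its image. The union of the images of these morphisms is the \emph{non-rigid locus} $\NRL(M)$, and $M$ has \emph{generic rigidity} if $\NRL(M)$ is not Zariski dense. Two questions are raised in \cite{CHSZ}.

\begin{description}
\item[Question (A)] \emph{Are the families through a general point of $M$ rigid?}
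\item[Question (B)] \emph{What are the irreducible components of the Zariski closure of $\NRL(M)$?}
\end{description}

By a \emph{product in $M$} we mean a morphism $Y_1\times Y_2\to M$, generically finite onto its image, where $Y_1,Y_2$ are smooth irreducible curves. Taking general curves in $U$ and $U'$ shows that $\NRL(M)$ and the union of the products in $M$ have the same Zariski closure.

\subsection{Previous and motivating results}
Non-rigid families of abelian varieties and of K3 surfaces were studied by Faltings, Saito and Zucker \cite{Fal,SZ,Sai}. The closest earlier work is \cite{CHSZ}. Its main theorem \cite[Theorem 1.2]{CHSZ} gives generic rigidity when $M$ carries a polarized $\Zbb$-VHS with generically finite period map, under two further hypotheses:
\begin{itemize}
\item the derived Mumford--Tate group is $\Qbb$-simple;
\item the Mumford--Tate domain is not a bounded symmetric domain of rank $\geq2$.
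\end{itemize}
The proof uses the geometric Zilber--Pink theorem of Baldi, Klingler and Ullmo \cite{BKU}, which was later refined in \cite{BU}. Engel, Lin and Tayou \cite{ELT} proved a related finiteness theorem for Hodge generic families.

For Question (B), it is conjectured in \cite[Conjecture 4.5.1]{CHSZ} that each component is either dominated by a family of products or birational to a Shimura variety of rank $\geq 2$. This is deduced there, for injective period maps, from a finiteness conjecture. A variant is proved there for the products which are weakly special.

\subsection{Main results}
All Shimura varieties below are connected, and are quotients by arithmetic groups which need not be congruence groups.

\begin{definition}
Let $M$ be an irreducible variety with a polarized $\Zbb$-VHS.
\begin{enumerate}
\item $M$ is \emph{swept out by products} if there are two smooth families of curves $\mathcal Y_1,\mathcal Y_2$ over a variety $\mathcal B$ and a dominant morphism $\mathcal Y_1\times_{\mathcal B}\mathcal Y_2\to M$ whose restriction to each fibre is a product in $M$.
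\item $M$ is \emph{Shimura in codimension one} if it has a finite \'etale cover $M'$ with the following property. The period map of $M'$ is a morphism $M'\to S=\Gamma\bsh\Dcal$ to a Shimura variety of rank $\geq2$, with $\Qbb$-simple group and $\Gamma$ neat, and it is an isomorphism over the complement of a closed subset of codimension $\geq2$ in $S$.
\end{enumerate}
\end{definition}

\subsubsection{Rigidity}
Our main theorem removes both hypotheses above.

\begin{theorem}[Trichotomy]\label{main}
Let $M$ be a normal irreducible quasi-projective variety carrying a polarized $\Zbb$-VHS whose period map is generically finite onto its image. Then exactly one of the following holds:
\begin{enumerate}
\item $M$ has generic rigidity;
\item $M$ is swept out by products;
\item $\NRL(M)$ is Zariski dense and $M$ is Shimura in codimension one.
\end{enumerate}
\end{theorem}

The theorem describes $M$ itself, which is much more restrictive than describing its period image. For example, let $S$ be a Shimura variety with $\Qbb$-simple group in which products are dense. The theorem says that they cease to be dense as soon as one removes a divisor from $S$ or passes to a ramified cover of $S$.

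\begin{theorem}[Simple monodromy]\label{simple}
Let $M$ be as in Theorem \ref{main}, with $\Qbb$-simple algebraic monodromy group. If $\NRL(M)$ is Zariski dense, then $M$ is Shimura in codimension one and $\NRL(S)\neq\varnothing$. The converse holds in each of the following cases:
\begin{enumerate}
\item[(a)] the period map of $M$ is proper;
\item[(b)] $S$ contains a weakly special product $S_1\times S_2$ of positive-dimensional Shimura varieties with $\Qbb$-simple groups and $\dim S_2\geq2$, as $\mathcal A_g$ does for $g\geq3$.
\end{enumerate}
\end{theorem}

For proper period maps this is an exact criterion. One point remains undecided: outside case (b), we do not know whether deleting a subset of codimension $\geq2$ from $S$ can destroy the density of products.

\subsubsection{Zariski closure of $\NRL(M)$}
Theorem \ref{main} can be applied to each component of the closure. This proves \cite[Conjecture 4.5.1]{CHSZ}.

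\begin{theorem}[Structure of the closure]\label{structure}
Let $M$ be a quasi-projective variety carrying a polarized $\Zbb$-VHS with quasi-finite period map. Each irreducible component of the Zariski closure of $\NRL(M)$ either is swept out by products, or has a normalization which is Shimura in codimension one. In the second case it is birational to a Shimura variety of rank $\geq2$.
\end{theorem}

\subsection{Applications to moduli spaces}

\begin{corollary}\label{applications}
Generic rigidity holds for:
\begin{enumerate}
\item every $M$ as in Theorem \ref{simple} which has a nonconstant regular function;
\item the moduli stack of smooth hypersurfaces of degree $d$ in $\Pbb^{n+1}$, for all $d\geq3$ and $n\geq2$;
\item the moduli stack of K3 surfaces with a primitive ample polarization of any given degree;
\item the moduli stack of curves of compact type of genus $g$, for all $g\geq3$.
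\end{enumerate}
\end{corollary}

In \cite[\S3.6]{CHSZ}, (2) is obtained for $n=2$, $d\geq5$ and for $n\geq3$, $d\geq6$, and (4) is obtained for $g\geq10$. The bound in (4) is sharp, because for $g=2$ the stack is $\mathcal A_2$. For K3 surfaces, cubic fourfolds and genus $3$, the period map dominates a Shimura variety in which products are dense.

\subsection{Method and organization of the paper}
We regard a dense sequence of products as a single point of $M$ over an ultraproduct of function fields. This field carries two derivations and a height. Heights on ultraproducts go back to Robinson and Roquette \cite{RR} and are the subject of the theory of globally valued fields \cite{BDHS}. Section \ref{sec-prelim} sets up what we need.

Section \ref{sec-generic} locates the period image of this point. We apply Ax--Schanuel to many slices at once, a device familiar from the model theory of uniformizing equations \cite{BCFN,PS}.

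Section \ref{sec-covers} is the main step. It treats ramified covers and omitted divisors. The height of the $k$-th derivative of a function along $Y_1$ stays bounded as $k$ grows. A ramified or omitted divisor gives that function movable singularities, and Siu's inequality then forces the height to grow linearly in $k$. The use of Siu's inequality for heights of generic points follows Yuan \cite{Yuan}. The statement on covers was suggested by the toric Bertini theorems of Zannier and of Fuchs, Mantova and Zannier \cite{Zan,FMZ}, and Lemma \ref{gcd} by the gcd estimates of Corvaja and Zannier \cite{CZ}.

Section \ref{sec-proofs} proves the three theorems, and Section \ref{sec-examples} treats the examples.

\section{Preliminaries}\label{sec-prelim}

This section collects the Hodge theory that we use and introduces the ultraproduct and its height. Varieties are quasi-projective. On a singular variety, a VHS is a polarized local system with a holomorphic Hodge filtration which is horizontal on the smooth locus. To \emph{shrink} a variety is to replace it by a dense open subset.

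\subsection{Period maps and frames}\label{frames}
Let $M$ be normal and irreducible, with a polarized $\Zbb$-VHS. Let $\Gbf_j$ be the $\Qbb$-simple factors of the adjoint generic Mumford--Tate group, and $\gfrak_j$ their complex Lie algebras. After replacing $M$ by a finite \'etale cover, the period map takes the form
\[
\Phi=(\Phi_j):M\longrightarrow\prod_j\Gamma_j\bsh\Dcal_j
\]
with $\Gamma_j$ neat and arithmetic. By \cite[Theorem 1.1]{BBT}, $\Phi_j$ is a dominant morphism to a quasi-projective variety $M_j$ which is a closed analytic subset of $\Gamma_j\bsh\Dcal_j$. We use freely the theorem of Andr\'e and Deligne \cite{And} that the algebraic monodromy group is a normal subgroup of the derived generic Mumford--Tate group. In particular, if $\dim M_j>0$, then $M_j$ has algebraic monodromy group $\Gbf_j$.

Fix $o_j\in\Dcal_j$. Let $Q_j\subset\Gbf_j(\Cbb)$ be its stabilizer for the action on the compact dual $\check\Dcal_j$, and let $\qfrak_j$ be the Lie algebra of $Q_j$. The \emph{frame bundle} is
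\[
P_j=\{\Gamma_jg\in\Gamma_j\bsh\Gbf_j(\Cbb):\ go_j\in\Dcal_j,\ \Gamma_jgo_j\in M_j^{\rm sm}\}.
\]
It is the reduction to $Q_j$, given by the Hodge filtration, of the flat $\Gbf_j(\Cbb)$-torsor on $M_j^{\rm sm}$. By the regularity theorems of Deligne and Schmid, $P_j$ and the Maurer--Cartan form $\omega=g^{-1}dg$ on it are algebraic. In the same way, any smooth variety mapping to $M$ carries an algebraic frame bundle, compatibly with pullback.

The next lemma is the decomposition of the monodromy of a product \cite[\S3.3]{CHSZ}, expressed in terms of frames.

\begin{lemma}\label{splitting}
Let $Y_1\times Y_2\to M$ be a product. After replacing each $Y_i$ by an open subset of a finite cover, the $j$-th frame bundle on $Y_1\times Y_2$ has an algebraic section $p$ such that $p^*\omega$ is the sum of a form on $Y_1$ and a form on $Y_2$.
\end{lemma}

\begin{proof}
We may assume that the Zariski closures $\Hbf_i\subset\Gbf_j$ of the images of $\pi_1(Y_i)$ are connected. They are semisimple and commute with each other. They are normalized by the Hodge structure at every point, and the lifted period map $\widetilde\Phi_j$ sends each slice in the direction of $Y_i$ into an orbit of $\Hbf_i(\Rbb)^+$.

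Let $o'$ be a value of $\widetilde\Phi_j$. Its stabilizer in $\Hbf_1(\Cbb)\times\Hbf_2(\Cbb)$ is parabolic, hence is a product. So the orbit of $o'$ is a product of two flag varieties, and in it $\widetilde\Phi_j(y_1,y_2)=(\phi_1(y_1),\phi_2(y_2))$.

The map $\phi_i$ is an algebraic parabolic reduction of the flat $\Hbf_i(\Cbb)$-torsor on $Y_i$. Over an open subset of a finite cover this reduction has an algebraic section, that is, an equivariant map $\psi_i:\widetilde Y_i\to\Hbf_i(\Cbb)$ with $\psi_io'=\phi_i$. Choose $g'$ with $g'o_j=o'$ and put $p=\Gamma_j\psi_2\psi_1g'$. Since $\psi_1$ and $\psi_2$ commute, $p^*\omega=\Ad(g')^{-1}(\psi_1^{-1}d\psi_1+\psi_2^{-1}d\psi_2)$.
\end{proof}

We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[{\cite[Theorem A]{BCFN}, see also \cite[\S3.1]{BT}}]\label{AS}
Let $G$ be a connected semisimple complex group. Consider a flat algebraic $G$-torsor with regular singularities and Zariski dense monodromy on a smooth irreducible variety $X$. Let $c$ be a nonconstant holomorphic germ of a curve in $X$ whose Zariski closure has algebraic monodromy group $G$. Then the Zariski closure of a horizontal lift of $c$ has dimension $>\dim G$.
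\end{theorem}

\subsection{Constructing products}

\begin{lemma}\label{sweep}
\begin{enumerate}
\item Let $V_1,V_2$ be smooth irreducible varieties, and let $\sigma:V_1\times V_2\dashrightarrow M$ be defined outside a closed subset of codimension $\geq2$. Suppose that at a general point some tangent vector of $V_1$ and some tangent vector of $V_2$ have linearly independent images. Then a general point of the image of $\sigma$ lies on a product in $M$.
\item Let $M$ be irreducible and defined over a countable algebraically closed field $k_0\subset\Cbb$. If some product in $M$ lies in no proper closed subvariety defined over $k_0$, then $M$ is swept out by products.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For general complete intersection curves $Y_i\subset V_i$, the surface $Y_1\times Y_2$ meets the indeterminacy locus in a finite set. Remove from $Y_1$ the image of this set.

(2) Spread the product out over a finitely generated $k_0$-algebra. The closure of the image of the resulting family is defined over $k_0$, so it is $M$. Now extend scalars to $\Cbb$.
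\end{proof}

\subsection{The ultraproduct and its places}\label{ultra}
Let $(Y_1^\nu,Y_2^\nu)_{\nu\geq1}$ be a sequence of pairs of curves. Let $K_i^\nu$ be an algebraic closure of $\Cbb(Y_i^\nu)$, with a nonzero derivation $\partial_i$ over $\Cbb$. Let $K^\nu$ be the fraction field of $K_1^\nu\otimes_\Cbb K_2^\nu$. Denote by $K_1,K_2\subset K$ the ultraproducts along a nonprincipal ultrafilter.

The derivations $\partial_1,\partial_2$ of $K$ commute, and $\ker\partial_2=K_1$, $\ker\partial_1=K_2$. The fields $K_1$ and $K_2$ are algebraically closed and linearly disjoint over their intersection, which is the ultrapower of $\Cbb$. We write $\partial=\partial_1$, and use angle brackets for generated differential fields.

The ultrapower of $\Cbb$ is algebraically closed and has the cardinality of $\Cbb$. Given a countable subfield $k_0\subset\Cbb$, \emph{we identify the ultrapower with $\Cbb$ by an isomorphism over $k_0$}. Thus $K$ is an extension of $\Cbb$. By \L o\'s's theorem, any finite diagram of complex varieties is the ultraproduct of a sequence of such diagrams, and the sequence is constant if the diagram is defined over $k_0$.

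\begin{lemma}\label{realize}
Every differential subfield of $K$ which is finitely generated over $\Cbb$ embeds over $\Cbb$ into the field of meromorphic functions on a bidisc, in such a way that $\partial_1,\partial_2$ become the partial derivatives.
\end{lemma}

\begin{proof}
Let $E$ be the differential field generated over $\Qbb$ by the generators, and put $k=E\cap\Cbb$, a countable field. Seidenberg's theorem \cite{Sei}, \cite[Theorem 1]{PPR} says that a finitely generated differential extension of a countable differential field of meromorphic functions embeds, over that field, into the meromorphic functions on a smaller domain. So $E$ embeds over $k$. A differential field is linearly disjoint, over its own constants, from the constants of any extension. Hence the embedding extends to $E\cdot\Cbb$.
\end{proof}

Finitely many elements of $K^\nu$ always lie in $K_1^\nu(Y)$, where $Y$ is the smooth completion of a finite cover of $Y_2^\nu$. A \emph{place} is a point $w\in Y(K_1^\nu)$. It is \emph{fixed} if $w\in Y(\Cbb)$, and \emph{moving} otherwise. We have:
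\begin{itemize}
\item at a fixed place, $\ord_w\partial u\geq\ord_wu$;
\item at a moving place, the local ring contains $\Cbb(Y)$ and is stable under $\partial$, and $\ord_w\partial u=\ord_wu-1$ whenever $\ord_wu\neq0$.
\end{itemize}
Indeed, a fixed place has a local parameter killed by $\partial$. A moving place has a local parameter $t-t(w)$ with $t\in\Cbb(Y)$, and $\partial(t(w))\neq0$.

Every sum or count over places is divided by $\deg(Y/Y_2^\nu)$. Those used below are then independent of $Y$, and in the ultraproduct they are hyperreal numbers. In particular we have the \emph{height}
\[
h(u_0:\dots:u_r)=\sum_w\max_i(-\ord_wu_i),\qquad h(u)=h(1:u).
\]
The height $h(z)$ of a $K$-point of a variety refers to a fixed projective embedding. For hyperreal numbers, $\alpha=O(\beta)$ means $\alpha\leq C\beta$ for some real $C$, and $\alpha=o(\beta)$ means $\alpha\leq\varepsilon\beta$ for every real $\varepsilon>0$.

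A point $z\in Z(K)$ is \emph{integral} if it specializes to a point of $Z$ at every moving place. It \emph{meets} a closed subset at a moving place $w$ if its specialization at $w$ lies in that subset. Points over $K_1$ or $K_2$ are integral, and so are the points defined by sequences of morphisms from $Y_1^\nu\times Y_2^\nu$.

\begin{lemma}\label{etale}
An integral point lifts to an integral point along every finite \'etale cover.
\end{lemma}

\begin{proof}
For almost all $\nu$, the point is a rational map from a product of curves which is defined outside finitely many points and fibres of the two projections. After shrinking the curves, it is a morphism. A subgroup of finite index in $\pi_1(Y_1)\times\pi_1(Y_2)$ contains a product of subgroups of finite index. So the morphism lifts after passing to finite covers of the two curves.
\end{proof}

\subsection{A lower bound for heights}
Let $F\subset K$ be a finitely generated extension of $K_1$, of transcendence degree $n\geq1$. Let $\mathbf v$ be a finite tuple of generators, and put $h_F=h(1:\mathbf v)>0$. Then $h(u)=O(h_F)$ for every $u\in F$.

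\begin{lemma}\label{siu}
Suppose that for all large $k$ there are algebraically independent $u_{1,k},\dots,u_{n,k}\in K_1[\mathbf v]$, of degree $\leq Ck$ in $\mathbf v$, such that
\[
[F:K_1(u_{1,k},\dots,u_{n,k})]\geq ck^n .
\]
Here $c,C>0$ are real and independent of $k$. Then $\sum_ih(u_{i,k})\geq c'k\,h_F$ for a real $c'>0$ independent of $k$.
\end{lemma}

\begin{proof}
Let $H$ be the hyperplane class on the projective model of $F$ defined by $(1:\mathbf v)$. Pass to a model on which the $u_{i,k}$ are morphisms to $\Pbb^1$, and put $L=\sum_iu_{i,k}^*\Ocal(1)$. Both $L$ and $H$ are nef, and $nCkH-L$ is effective. Hence
\[
L^{n-1}H\leq(nCk)^{n-1}H^n,\qquad L^n\geq ck^n.
\]
By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $L-tH$ is big as soon as $L^n>nt\,L^{n-1}H$. So $L-c'kH$ is big for some rational $c'>0$ independent of $k$. The inclusion $F\subset K$ is a $K$-point of the model which lies on no divisor. Its degree with respect to an effective divisor is therefore $\geq0$, and this is the asserted inequality.
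\end{proof}

Suppose that $F$ is stable under $\partial$. After inverting a common denominator, we may choose $\mathbf v$ so that $K_1[\mathbf v]$ is stable under $\partial$ and contains any given finite subset of $F$. Then $\partial$ raises degrees in $\mathbf v$ by a bounded amount. The degree hypothesis of Lemma \ref{siu} will always be obtained in this way.

\section{The generic point of the non-rigid locus}\label{sec-generic}

In this section we attach a point $z\in M(K)$ to a Zariski dense non-rigid locus and describe its image under the period map. We then show that points of this kind rarely meet subsets of codimension two.

\subsection{Split points}
Let $S=\Gamma\bsh\Dcal=\prod_jS_j$ be a finite, possibly empty, product of positive-dimensional Shimura varieties $S_j=\Gamma_j\bsh\Dcal_j$, with $\Qbb$-simple adjoint groups and neat $\Gamma_j$. We write $\Gbf$, $\gfrak$, $Q$, $\qfrak$, $o$, $P$ for the products of the objects of \S\ref{frames}. Now $P$ is open in $\Gamma\bsh\Gbf(\Cbb)$, so $\omega$ identifies each $\xi\in\gfrak$ with a regular vector field on $P$.

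\begin{definition}\label{def-split}
Let $X_1,X_2$ be smooth irreducible affine varieties, and put $T=X_1\times X_2\times S$. A point $\theta=(a,b,s)\in T(K)$ is \emph{split} if:
\begin{enumerate}
\item $a\in X_1(K_1)$ and $b\in X_2(K_2)$, and both are generic over $\Cbb$;
\item $s$ lifts to an integral point $p\in P(K)$ which is generic over $K_1K_2$;
\item $A=\omega(\partial p)$ lies in $\gfrak\otimes K_1$, and for each $j$ its $j$-th component is not in $\qfrak_j\otimes K_1$.
\end{enumerate}
\end{definition}

A split point is integral, and $(b,p)$ is a generic point of $X_2\times P$ over $K_1$. We again obtain a split point after any of the following operations: shrinking $X_i$; replacing $X_i$ by a generically finite cover, or by a variety which it dominates; omitting factors of $S$; replacing $\Gamma_j$ by a subgroup of finite index. The last case uses Lemma \ref{etale}.

\subsection{The period image}\label{construct}
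Let $M$ be as in \S\ref{frames}, with $\Phi$ generically finite and $\NRL(M)$ Zariski dense. The Hodge locus of $M$ is a countable union of proper subvarieties \cite{CDK}. Choose a countable algebraically closed field $k_0\subset\Cbb$ over which these subvarieties and all the algebraic data of \S\ref{frames} are defined.

Enumerate the proper closed subvarieties of $M$ defined over $k_0$, and choose a product $Y_1^\nu\times Y_2^\nu\to M$ contained in none of the first $\nu$ of them. This sequence defines an integral point $z\in M(K)$ which is generic over $k_0$. It lies neither in $M(K_1)$ nor in $M(K_2)$.

Put $s_j=\Phi_j(z)$. Lemma \ref{splitting} gives lifts $p_j\in P_j(K)$ of $s_j$ with $\omega(\partial p_j)\in\gfrak_j\otimes K_1$. Let $J$ be the set of those $j$ for which $s_j$ lies neither in $M_j(K_1)$ nor in $M_j(K_2)$.

\begin{proposition}\label{image}
For $j\in J$, the variety $M_j$ equals $\Gamma_j\bsh\Dcal_j$ and is a Shimura variety. The point $p=(p_j)_{j\in J}$ is generic over $K_1K_2$.
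\end{proposition}

\begin{proof}
All products below are over $J$. Put $\Gbf=\prod\Gbf_j$, $\Gamma=\prod\Gamma_j$ and $X=\prod M_j^{\rm sm}$. We have
\[
\dim\prod P_j=\dim\Gbf-\sum(\dim\Dcal_j-\dim M_j).
\]
So it suffices to show that $p$ has transcendence degree $\geq\dim\Gbf$ over $K_1K_2$. Indeed, this gives $M_j=\Gamma_j\bsh\Dcal_j$. The whole tangent bundle of $\Dcal_j$ is then horizontal, so $(\Gbf_j,\Dcal_j)$ is a Shimura datum.

Suppose the contrary. Then $p$ has transcendence degree $<\dim\Gbf$ over $\Cbb(\alpha_1,\alpha_2)$, for some finite tuples $\alpha_i$ in $K_i$. By Lemma \ref{realize} we may regard $\alpha_1(t)$, $\alpha_2(t')$, $z(t,t')$ and $p(t,t')$ as holomorphic maps on a bidisc. Since $\omega(\partial p)$ depends only on $t$, we have $p(t,t')=\Gamma\gamma(t')\psi(t)$ for holomorphic maps $\gamma,\psi$ to $\Gbf(\Cbb)$.

Take very general $t_1',\dots,t_m'$. The functions $\psi(t),p(t,t_1'),\dots,p(t,t_m')$ of $t$ have transcendence degree at most $C+m(\dim\Gbf-1)$ over $\Cbb$, with $C$ independent of $m$. Let $c(t)$ be the image of $(p(t,t_i'))_i$ in $X^m$. Then $(p(t,t_i')\psi(t)^{-1})_i$ is a horizontal lift of $c$. For $m\geq C$ this contradicts Theorem \ref{AS}, once we know that the Zariski closure of $c$ has algebraic monodromy group $\Gbf^m$.

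Let $\hfrak$ be the Lie algebra of that monodromy group, a rational subspace of $\gfrak^m$. It is a sub-Hodge structure along $c$. There are only countably many rational subspaces, and being a sub-Hodge structure is a closed analytic condition. Since the $t_i'$ are very general, $\hfrak$ is therefore a sub-Hodge structure for \emph{all} values of $(t,t_1',\dots,t_m')$.

Some values of $z$ are Hodge generic in $M$. Hence the projection of $\hfrak$ to each of the $m$ copies of $\gfrak$ is an ideal. This ideal is $\gfrak$, because each $s_j$ varies with $t$ and so has infinite monodromy along the closure of $c$.

If $\hfrak\neq\gfrak^m$, then by Goursat's lemma the projection of $\hfrak$ to some pair of $\Qbb$-simple factors is the graph of an isomorphism. These two factors lie in different copies of $\gfrak$, say $\gfrak_j$ in the $i$-th copy and $\gfrak_{j'}$ in the $i'$-th. The graph is a sub-Hodge structure, so $s_{j'}(t,t'_{i'})$ is determined by $(t,t'_i)$. Thus $s_{j'}$ is independent of $t'$, which contradicts $j'\in J$.
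\end{proof}

In particular $M_j$ is smooth for $j\in J$, so $p$ is integral by Lemma \ref{splitting}. Group the $s_j$ with $j\notin J$ into a tuple $a$ over $K_1$ and a tuple $b$ over $K_2$. Let $X_1$ and $X_2$ be smooth affine open subsets of their Zariski closures over $\Cbb$, and put $S=\prod_{j\in J}M_j$. We conclude:
\begin{equation}\label{is-split}
\Phi(z)\ \text{is a split point of}\ T=X_1\times X_2\times S.
\end{equation}

\subsection{Subsets of codimension two}

\begin{lemma}\label{gcd}
Let $\theta\in T(K)$ be split, and let $W\subset T$ be closed of codimension $\geq2$. The number of moving places at which $\theta$ meets $W$ is $o(h(\theta))$.
\end{lemma}

\begin{proof}
It suffices to count the places at which $s$ specializes into a given affine open $U\subset S$. Call their number $N$. Through $(b,p)$, the ring $R=K_1\otimes\Ocal(X_2\times P|_U)$ is a subring of $K$, on which $\partial$ acts as $\partial\otimes1+A$. The fibre $W_a$ has codimension $\geq2$ in $(X_2\times S)_{K_1}$. Let $W'\subset\operatorname{Spec}R$ be its preimage, which we may assume nonempty, and let $I\subset R$ be the ideal of $W'$.

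Choose generators $u_1,\dots,u_r$ of $\Ocal(X_2\times U)$, and give $\partial^ju_l$ the weight $j+1$. Let $R_m$ be the $K_1$-span of the monomials of weight $\leq m$ in the $\partial^ju_l$. Then $\partial R_m\subset R_{m+1}$, the elements of $R_m$ have degree $O(m)$ in fixed generators of $R$, and
\[
h(\sigma)\leq m\,h(1:u_1:\dots:u_r)\qquad(\sigma\in R_m).
\]
Let $n$ be the transcendence degree of the $\partial^ju_l$ over $K_1$. Then $\dim R_m\geq cm^n$ for some $c>0$.

We claim that the image of $R_m$ in $R/I$ has dimension $O(m^{n-2})$. For $\xi\in\gfrak\otimes K_1$, the commutator $[\partial,\xi]$ is the vector field $\nabla\xi=\partial\xi+[A,\xi]$. If $\xi,\nabla\xi,\dots,\nabla^{j-1}\xi$ lie in $\qfrak\otimes K_1$, it follows that $\xi(\partial^ju_l)=(-1)^j(\nabla^j\xi)(u_l)$. So at \emph{every} closed point of $\operatorname{Spec}R$, the common kernel of the differentials of the $\partial^ju_l$ is
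\[
\lfrak=\{\xi:\ \nabla^j\xi\in\qfrak\otimes K_1\text{ for all }j\geq0\}.
\]
Thus $n=\dim R-\dim\lfrak$. As $W'$ is stable under $Q$, the space $\lfrak$ is tangent to $W'$. Hence on each component of $W'$ the $\partial^ju_l$ have transcendence degree $\leq n-2$. The algebra that they generate there restricts injectively to a suitable subvariety of dimension $\leq n-2$, and the claim follows.

Fix an integer $e\geq1$. The sets $V_j=\{\sigma\in R_m:\partial^i\sigma\in I\text{ for }i<j\}$ are $K_1$-subspaces, and $V_{j+1}$ is the kernel of the $K_1$-linear map $\sigma\mapsto\partial^j\sigma\bmod I$ on $V_j$. By the claim, $V_{em}$ has codimension $O_e(m^{n-1})$ in $R_m$. For large $m$ it therefore contains some $\sigma\neq0$.

At each of the places being counted, $\partial^j\sigma$ vanishes for all $j<em$, so $\ord_w\sigma\geq em$. Hence $emN\leq h(\sigma)\leq m\,h(1:u_1:\dots:u_r)$. Since $e$ is arbitrary, $N=o(h(\theta))$.
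\end{proof}

\section{Ramified covers and omitted divisors}\label{sec-covers}

Throughout this section, $\theta=(a,b,s)$ is a split point of $T=X_1\times X_2\times S$. We show that $\theta$ lifts only to covers which essentially come from the factors, and that it can avoid only divisors of a special shape.

\subsection{Statements}
A prime divisor of $T$ is \emph{fibral} if it is the preimage of a divisor of $X_1$ or of $X_2$. Fibral divisors can be removed by shrinking $X_1$ and $X_2$.

Let $B\subset T$ be a reduced divisor without fibral components. We call $B$ \emph{degenerate} if, after shrinking $X_2$, it is the preimage of a divisor of $X_1\times X_2'\times S'$, where $S=S'\times S''$ is a partition of the factors, $X_2\to X_2'$ is smooth and surjective, and $\dim(X_2\times S'')>\dim X_2'$.

We write $\beta$ for a local equation of $B$. We write $B_y$ and $B_{x,y}$ for the fibres of $B$ over $y\in X_2$ and $(x,y)\in X_1\times X_2$. A subset of $S$ and its preimage in $\Dcal$ are denoted by the same letter. If $B$ is not degenerate, then:
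\begin{itemize}
\item[(N1)] for general $(x,y)$ and every $j$, the divisor $B_{x,y}$ is not a union of fibres of $S\to\prod_{l\neq j}S_l$;
\item[(N2)] for general $y$, there is no nonzero $\eta\in T_yX_2$ such that the derivative $\eta\beta$ vanishes on $B_y$.
\end{itemize}
For (N2), consider the rational map $y\mapsto\overline{B_y}$ to the Hilbert scheme of a compactification of $X_1\times S$. It is generically finite, since otherwise its image could serve as $X_2'$. So it is generically immersive, and its differential is $\eta\mapsto\eta\beta|_{B_y}$.

\begin{theorem}\label{covers}
\begin{enumerate}
\item Let $\pi:Z\to T$ be finite and surjective, with $Z$ normal and irreducible. If $\theta$ lifts to $Z(K)$, then every component of the branch divisor of $\pi$ is fibral.
\item Let $B\neq0$ be a reduced divisor without fibral components, and let $W\subset B$ be closed and nowhere dense. If $\theta$ meets $W$ at every moving place at which it meets $B$, then $B$ is degenerate.
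\end{enumerate}
\end{theorem}

We will deduce this in \S\ref{descent} from the following special case.

\begin{proposition}\label{core}
Let $B\neq0$ be a reduced divisor without fibral components. Then $B$ is degenerate in each of the following two situations.
\begin{itemize}
\item[(R)] $B$ is the branch divisor of a cover $\pi:Z\to T$ as in Theorem \ref{covers}(1), and $\theta$ lifts to $z\in Z(K)$. If $S$ is a point, the general fibre of $Z\to X_2$ is irreducible. Otherwise, the cover of $\Dcal\setminus B_{x,y}$ induced by $\pi$ is connected for general $(x,y)$.
\item[(P)] $B$ is as in Theorem \ref{covers}(2). In this case we put $Z=T$ and $z=\theta$.
\end{itemize}
\end{proposition}

In \S\S\ref{aux}--\ref{movable} we assume (R) or (P) with $B$ not degenerate, and derive a contradiction.

\subsection{A function whose derivatives have bounded height}\label{aux}
The canonical bundle of $S$ is ample \cite{BB}, and so is its pullback $\mathcal L$ to $T$. Take $m$ large, so that $\mathcal L^m$ is generated by global sections $\sigma_1,\dots,\sigma_r$.
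\begin{itemize}
\item In case (R), choose a section $f$ of $\pi^*\mathcal L^m$ which separates the points of a general fibre of $\pi$.
\item In case (P), choose a section $f$ of $\mathcal L^m(B)$ with a pole along every component of $B$.
\end{itemize}
The form $\omega$ trivializes $\mathcal L$ over $P$. So $f$ is a rational function on $Z\times_SP$ with $f(\,\cdot\,q)=\chi(q)f$ for $q\in Q$. Here $\chi^{\pm1}$ is the character of $Q$ on a line in a representation of $\Gbf(\Cbb)$. We also write $f\in K^\times$ for the value at $(z,p)$.

\begin{lemma}\label{bounded}
There is a real $C$ such that $h(f:\partial f:\dots:\partial^kf)\leq C\,h(z)$ for every $k$. If $S$ is a point, then also $h(\partial^kf)\leq C\,h(z)$ for every $k$.
\end{lemma}

\begin{proof}
Let $N$ be the number of moving poles of $f$. The point $(z,p)$ is integral, since $\pi$ is finite. So $N=0$ in case (R). In case (P), $N=o(h(z))$ by Lemma \ref{gcd}. Hence $kN\leq h(z)$ for every $k$. The rules of \S\ref{ultra} give $h(\partial^kf)\leq h(f)+kN$, which proves the second assertion. Together with $\sum_w\ord_wf=0$, they also give
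\[
h(f:\partial f:\dots:\partial^kf)\leq\sum_{w\text{ moving}}\max(\ord_wf,0)+kN .
\]
At each moving place one of the $\sigma_l$ is a unit. So the sum is at most $h(1:\sigma_1/f:\dots:\sigma_r/f)$. This is $O(h(z))$, because $\sigma_l/f\in\Cbb(Z)$.
\end{proof}

\subsection{The case without Shimura factor}\label{noS}
We need independent copies of $K_1$. Replace $K_1^\nu$ by an algebraic closure of the function field of $(Y_1^\nu)^r$, and denote the resulting ultraproducts by $\widehat K_1\subset\widehat K$. There are $r$ embeddings $u\mapsto u^{(i)}$ of $K$ into $\widehat K$ over $K_2$, and $r$ corresponding derivations. The embeddings preserve heights, and the fields $K_1^{(1)},\dots,K_1^{(r)},K_2$ are algebraically independent over $\Cbb$. Lemma \ref{siu} and the remark after it hold for $\widehat K_1\subset\widehat K$, with the same proof.

Let $B_0\subset X_1\times X_2$ be a reduced divisor without fibral components, with local equation $\beta$. For general $y$, consider the covectors $d_y\beta(x,y)\in T_y^*X_2$, where $x$ runs over the smooth points of $(B_0)_y$. Let $r$ be the dimension of their span.

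In the $r$-th fibre power over $X_2$ of the smooth locus of $B_0\to X_2$, let $\Sigma$ be a component of the open set on which the $r$ covectors are independent. It is smooth over each factor $B_0$. By the independence of the covectors, it is also smooth over $X_1^r$.

\begin{lemma}\label{position}
Let $q\in X_2$ be a generic point, over $\widehat K_1$, of a component of the fibre of $\Sigma$ over $(a^{(1)},\dots,a^{(r)})$. Then $q$ is a generic point, over $K_1^{(i)}$, of a component of $(B_0)_{a^{(i)}}$. Moreover $\partial\beta$ is a unit at the generic point of each component of $(B_0)_a$.
\end{lemma}

\begin{proof}
The point $(a^{(1)},\dots,a^{(r)},q)$ is generic in $\Sigma$ over $\Cbb$, so $(a^{(i)},q)$ is generic in a component of $B_0$. The field $K_1^{(i)}$ is independent from $\Cbb(a^{(1)},\dots,a^{(r)},q)$ over $\Cbb(a^{(i)})$. This gives the first assertion.

If $\partial\beta$ vanished on a component of $(B_0)_a$, the ideal of that component in $K_1\otimes\Ocal(X_2)$ would be stable under $\partial$. It would then be defined over the constants $\Cbb$. As $a$ is generic, $B_0$ would have a fibral component.
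\end{proof}

\begin{proof}[Proof of Proposition \ref{core} when $S$ is a point]
Take $B_0=B$. By (N2), $r=n:=\dim X_2$, and $n\geq1$ because $B\neq0$. Let $B_i$ be the component of $B$ dominated by the $i$-th projection of $\Sigma$. In case (R) let $E_i\subset Z$ be a ramification divisor over $B_i$, and in case (P) let $E_i=B_i$.

Along each component of $(E_i)_a$, the function $\partial^kf$ has a pole of order $\geq k-O(1)$. In case (P) this is clear, since $\partial\beta$ is a unit. In case (R), work \'etale locally and write $\varrho^e=\beta$ and $f=\sum_{l=0}^{e-1}f_l\varrho^l$, where $e>1$ is the ramification index and the $f_l$ come from the base. Since $f$ separates the sheets, $f_l\neq0$ for some $l>0$. Each application of $\partial$ lowers the order of $f_l\varrho^l$ by exactly $e$. Terms with different $l$ have different orders modulo $e$, so they do not cancel.

After shrinking $X_2$, the $n$-th fibre power of $Z$ over $X_2$ is irreducible. So the components of its fibre over $(a^{(1)},\dots,a^{(n)})$ are conjugate over $\Cbb(a^{(1)},\dots,a^{(n)})$. One of them has function field $F=\widehat K_1(z^{(1)},\dots,z^{(n)})$. By conjugation, this component contains a point of $E_1\times_{X_2}\dots\times_{X_2}E_n$ lying over $\Sigma$.

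At that point, local equations $\varrho_1,\dots,\varrho_n$ of the $E_i$ are coordinates. By Lemma \ref{position}, the function $u_{i,k}=(\partial^kf)^{(i)}$ is a unit times $\varrho_i^{-m_i}$ there, with $m_i\geq k-O(1)$. The local degree of $(u_{1,k},\dots,u_{n,k})$ is $\prod m_i$, so
\[
[F:\widehat K_1(u_{1,k},\dots,u_{n,k})]\geq ck^n .
\]
Lemma \ref{siu} gives $\sum_ih(u_{i,k})\geq c'k\,h_F$. For large $k$ this contradicts Lemma \ref{bounded}.
\end{proof}

\subsection{Discs meeting the divisor}\label{discs}
From now until the end of \S\ref{movable}, $\dim S>0$. Put $k_1=\Cbb\langle a,A\rangle\subset K_1$. By Lemma \ref{realize} we regard $a$ and $A$ as holomorphic functions on a small disc $\Delta$ centred at $0$. The set $a(\Delta)$ is Zariski dense in $X_1$.

Solve $\psi^{-1}\psi'=A$, and put $c(t)=\psi(t)o\in\check\Dcal$. By Definition \ref{def-split}(3), $c$ is nonconstant in each $\check\Dcal_j$. For $\lambda=(y,g)\in X_2\times\Gbf(\Cbb)$ consider the curve
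\[
\Delta_\lambda(t)=(a(t),\,y,\,g\,c(t))\in X_1\times X_2\times\Dcal,
\]
defined where $gc(t)\in\Dcal$. If it meets a component of $B$ transversally at $t=t_i$, then $t_i$ extends to a holomorphic function $t_i(\lambda)$ of the nearby parameters. Let $\lfrak_0\subset\gfrak$ be the space of vector fields on $\check\Dcal$ which vanish along $c$.

\begin{proposition}\label{disc}
There are a parameter $\lambda=(y,g)$ and a domain $\Omega\subset\Delta$, with $gc(\Omega)\subset\Dcal$ and $\Delta_\lambda(\Omega)\not\subset B$, such that:
\begin{enumerate}
\item the cover of $\Omega\setminus\Delta_\lambda^{-1}(B)$ induced by $Z$ is connected;
\item the differentials $dt_i$ of the transversal intersection points in $\Omega$ span a space of dimension $\dim X_2+\dim\gfrak/\lfrak_0$.
\end{enumerate}
\end{proposition}

The idea is to let the curve leave $\Dcal$ along a geodesic which is dense modulo $\Gamma$. Put $G^+=\Aut(\Dcal)^0$. We use the following standard facts.

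\begin{itemize}
\item[(D1)] (Partial Cayley transform, \cite{WK}.) The compact dual of an irreducible factor $\Dcal'$ of $\Dcal$ has an affine chart with coordinates $(\tau,v,w)\in\Cbb\times\Cbb^{n_1}\times\Cbb^{n_2}$ as follows. The group $\Gbf(\Cbb)$ contains all translations and homotheties of the chart, and an irreducible group of linear maps. The domain $\Dcal'$ contains a set $\{|w|<c_0,\ \operatorname{Im}\tau>C_0|v|^2\}$. There is a homomorphism $\mathrm{SL}_2(\Rbb)\to\Aut(\Dcal')$ which acts on the upper half plane $\Hbb\times0\times0$ in the usual way, and whose diagonal subgroup acts by $\delta_\rho(\tau,v,w)=(\rho^2\tau,\rho v,w)$.
\item[(D2)] The stabilizer in $G^+$ of a point of $\Dcal$ is connected. It acts on the tangent spaces of the irreducible factors by pairwise inequivalent irreducible representations, and it contains the scalar rotations.
\item[(D3)] $\Gamma_j$ is an irreducible lattice in $\Aut(\Dcal_j)^0$. So for each irreducible factor $\Dcal'$ of $\Dcal_j$, the group $\Gamma_j\Aut(\Dcal')^0$ is dense in $\Aut(\Dcal_j)^0$. In particular, a divisor of $S$ which is everywhere tangent to $\Dcal'$ is a union of fibres of $S\to\prod_{l\neq j}S_l$.
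\end{itemize}

For each $j$, choose an irreducible factor $\Dcal_j'$ of $\Dcal_j$ in which $c$ is nonconstant. Let $H\subset G^+$ be the image of $\mathrm{SL}_2(\Rbb)$ acting simultaneously on all the $\Dcal_j'$, and let $\delta_\rho\in H$ be its diagonal elements. Let $\iota:\Hbb\to\Dcal$ be a map equal to $\zeta\mapsto(\zeta,0,0)$ in each $\Dcal_j'$ and constant in the other factors.

By (D2), the tangent lines at a given point to the discs $g'\iota(\Hbb)$, $g'\in G^+$, span $\bigoplus_jT\Dcal_j'$. So by (D3), some such disc is transversal to any given prime divisor of $S$ at its general point.

\begin{lemma}\label{connected}
Let $B'\subset S$ be a divisor. Consider a finite unramified cover of $S\setminus B'$ which is connected over $\Dcal\setminus B'$. Then there is $g'\in G^+$ with $g'\iota(\Hbb)\not\subset B'$ such that the cover is connected over $g'\iota(\Hbb)\setminus B'$.
\end{lemma}

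\begin{proof}
For $g'$ with $g'\iota(\Hbb)\not\subset B'$, consider the number of components of the cover over $g'\iota(\Hbb)\setminus B'$. It is upper semicontinuous in $g'$. So it takes its minimum $\mu$ on a nonempty open set $\mathcal U\subset G^+$, and $\Gamma\,\mathcal UH=\mathcal U$.

We first show that $G^+\setminus\mathcal U$ lies in a countable union of submanifolds of real codimension $\geq2$. If $g'\notin\mathcal U$, then $\Gamma g'H$ is not dense. By Ratner's orbit closure theorem \cite{Rat2} and her countability theorem \cite[Theorem 1.1]{Rat1}, $g'Hg'^{-1}$ then lies in one of countably many proper closed connected subgroups $L$ with $\Gamma L$ closed.

Fix such an $L$. Write $\mathfrak m\subset\gfrak^+$ for the Lie algebras of $L\subset G^+$, and $\hfrak'$ for that of $g'Hg'^{-1}$. The tangent vectors at $g'$ to the real analytic set $\{g':g'Hg'^{-1}\subset L\}$ lie in $\{\xi\in\gfrak^+:[\xi,\hfrak']\subset\mathfrak m\}$. The quotient of $\gfrak^+$ by this subspace is a sum of nontrivial irreducible representations of $\hfrak'\simeq\mathfrak{sl}_2(\Rbb)$. So it is zero or has dimension $\geq2$.

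If it were zero, $\mathfrak m$ would contain the subalgebra generated by $[\hfrak',\gfrak^+]$. That subalgebra is an ideal, because $\gfrak^+$ is the sum of $[\hfrak',\gfrak^+]$ and the centralizer of $\hfrak'$. Then $L$ would contain every $\Aut(\Dcal_j')^0$, and $\Gamma L$ would be dense by (D3). This is impossible, and the assertion on the codimension follows. Consequently $\mathcal U$ is dense, and any path in $G^+$ with endpoints in $\mathcal U$ can be perturbed into $\mathcal U$.

Each $g'\in\mathcal U$ with $g'\iota(i)\notin B'$ partitions the fibre over $g'\iota(i)$ into $\mu$ blocks, according to the components over the disc. By the minimality of $\mu$, this partition is locally constant in $g'$. Paths in $\Dcal\setminus B'$ lift to $G^+$ with prescribed endpoints, and the lifts can be perturbed into $\mathcal U$. So the partitions form a single system of blocks which is preserved by parallel transport in $\Dcal\setminus B'$.

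A small loop around a general point of a component of $B'$ can be drawn in a transversal disc $g'\iota(\Hbb)$ with $g'\in\mathcal U$. It therefore maps each block to itself. The conjugates of these loops generate $\pi_1(\Dcal\setminus B')$, since $\Dcal$ is simply connected. As this group acts transitively on the fibre, $\mu=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disc}]
Write $B=B_1\cup(B_0\times S)$, where $B_0\subset X_1\times X_2$ and the components of $B_1$ dominate $X_1\times X_2$.

\emph{Step 1: the choice of $y$.} Move the centre of $\Delta$, shrink $\Delta$, and multiply $\psi$ on the left by a constant. By (D1) we may then assume that $c(\Delta)$ is bounded in the affine charts, and that the coordinate $\tau_j(t)$ of $c(t)$ in each $\Dcal_j'$ satisfies $|\tau_j'-1|<1/10$ on $\Delta$.

Apply Lemma \ref{position} to $B_0$, and specialize the copies $a^{(i)}$ to values $a(t_i)$. For a dense set of $(t_1,\dots,t_r)\in\Delta^r$ we obtain a point $y$, in any prescribed dense open subset of $X_2$, with two properties. The curve $(a(t),y)$ meets $B_0$ transversally at $t_1,\dots,t_r$. The covectors $d_y\beta(a(t_i),y)$ have the same span as all the $d_y\beta(x,y)$ with $x\in(B_0)_y$.

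Take $t_1,\dots,t_r$ close to a point of $\Delta$ on the positive imaginary axis. Then take $t_0$ close to $0$ such that $(a(t_0),y)$ is general in $X_1\times X_2$. The points $t_1,\dots,t_r$ lie in the sector
\[
\Omega_0=\{t\in\Delta:\ \operatorname{Im}(t-t_0)>|\operatorname{Re}(t-t_0)|\}.
\]
Put $B'=B_{a(t_0),y}\subset S$.

\emph{Step 2: the choice of $g$.} Let $g_0\in\Gbf(\Cbb)$ act on the chart of $\Dcal_j'$ by translating $c(t_0)$ to the origin and then multiplying by $\varepsilon/\tau_j'(t_0)$. In each of the other irreducible factors, let it map $c(\Delta)$ into the domain. On $\Omega_0$ the coordinates of $g_0c(t)$ in $\Dcal_j'$ satisfy $\operatorname{Im}\tau\geq\varepsilon|t-t_0|/3$, while $|v|$ and $|w|$ are $O(\varepsilon|t-t_0|)$. So $g_0c(\Omega_0)\subset\Dcal$ for small $\varepsilon>0$. Let $\Omega$ be the component of $\{t:g_0c(t)\in\Dcal\}$ which contains $\Omega_0$.

Put $t_\rho(\zeta)=t_0+\zeta/(\varepsilon\rho^2)$. As $\rho\to\infty$, the maps $\delta_\rho g_0c(t_\rho(\zeta))$ converge locally uniformly to a map $\iota(\zeta)$ as above. By the Howe--Moore theorem \cite{HM}, the flow $\delta_\rho$ is mixing on each $\Gamma_j\bsh\Aut(\Dcal_j)^0$, hence on $\Gamma\bsh G^+$. So there is $g_1\in G^+$ such that $\Gamma g_1\delta_\rho^{-1}$ accumulates at every point of $\Gamma\bsh G^+$ as $\rho\to\infty$. We take $g=g_1g_0$.

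For every $g'\in G^+$ there are then $\rho_m\to\infty$ and $\gamma_m\in\Gamma$ such that
\begin{equation}\label{limit}
g_m':=\gamma_mg_1\delta_{\rho_m}^{-1}\longrightarrow g',\qquad
\gamma_m\Delta_\lambda(t_{\rho_m}(\zeta))\longrightarrow(a(t_0),y,g'\iota(\zeta)),
\end{equation}
locally uniformly on $\Hbb$. For large $m$, the map $t_{\rho_m}$ sends any given compact connected subset of $\Hbb$ containing $i$ into $\Omega$.

\emph{Step 3: proof of (1).} Take $g'$ as in Lemma \ref{connected}. Finitely many loops in $g'\iota(\Hbb)\setminus B'$ generate a group acting transitively on a fibre. By \eqref{limit}, the corresponding loops in $\Omega\setminus\Delta_\lambda^{-1}(B)$ do the same for large $m$.

\emph{Step 4: proof of (2).} Let $(\eta,\xi)\in T_yX_2\oplus\gfrak$ be killed by all the $dt_i$, where $\xi$ varies $g$ by left translation. This means that $\eta\beta+\xi\beta=0$ at all transversal intersection points. We must show that $\eta=0$ and that $\xi$ vanishes along $gc$.

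Let $\Xi(t)$ be the value of $\Ad(g_1^{-1})\xi$ at $g_0c(t)$, written in the affine charts. If $\Xi\not\equiv0$, there is an integer $e$ such that $\rho^{-e}(\delta_\rho)_*\Xi(t_\rho(\zeta))$ converges to a field $\Xi_\infty(\zeta)$ whose coordinates are monomials in $\zeta$, not all zero. In particular $\Xi_\infty(i)\neq0$.

Next consider $\eta\beta$ on the hypersurface $\{(t,s'):(a(t),y,s')\in B_1\}$, near the general points of its fibre $B'$ over $t_0$. If it does not vanish identically there, let $l$ be its least order of vanishing along the components of this fibre, and write it as $(t-t_0)^l\phi(t,s')$.

Suppose that at least one of $e$ and $l$ is defined. Let $s_0\in\Dcal$ be a general point of a component of $B'$. Let $g'$ be such that $g'\iota$ meets $B'$ transversally at $g'\iota(i)=s_0$. By \eqref{limit}, $\Delta_\lambda$ has transversal intersections with $B$ at points $t_{\rho_m}(\zeta_m)$ with $\zeta_m\to i$.

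Translate the equation $\eta\beta+\xi\beta=0$ at these points by $\gamma_m$. The value of $\xi$ becomes $(g_m'\delta_{\rho_m})_*\Xi$. Divide by $\rho_m^{\max(e,-2l)}$, omitting an undefined exponent, and let $m\to\infty$. We obtain
\begin{equation}\label{tangent}
c_1\,\phi(t_0,s_0)+c_2\,d\beta\bigl(g'_*\Xi_\infty(i)\bigr)=0 .
\end{equation}
Here $c_1,c_2$ are independent of $s_0$ and $g'$, they are not both zero, and a term is absent if its exponent is undefined.

Composing $g'$ with a scalar rotation at $s_0$ preserves transversality and rotates the second term of \eqref{tangent} only. So both terms vanish. If $c_1\neq0$, this contradicts the choice of $l$. If $c_2\neq0$, then $d\beta$ kills an open subset of the orbit of $g'_*\Xi_\infty(i)$ under the stabilizer of $s_0$, hence the span of this orbit. By (D2), $B'$ is then everywhere tangent to any irreducible factor in which $\Xi_\infty(i)$ has a nonzero component. By (D3) this contradicts (N1).

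So $\Xi\equiv0$, and $\eta\beta$ vanishes on the part of $(B_1)_y$ considered above. That part is Zariski dense in $(B_1)_y$, because $a(\Delta)$ is Zariski dense in $X_1$ and $B'$ meets each component of $(B_1)_y$ in a general fibre. Hence $\eta\beta=0$ on $(B_1)_y$. The intersection points $t_1,\dots,t_r$ of Step 1 show that $\eta\beta=0$ on $(B_0)_y\times S$ as well. By (N2), $\eta=0$.
\end{proof}

\subsection{Movable singularities}\label{movable}

\begin{proof}[Proof of Proposition \ref{core} when $\dim S>0$]
Let $F=K_1\langle z,\partial f/f\rangle$ and $F_1=k_1\langle z,\partial f/f\rangle$ be the fields generated using $\partial$. As a subfield of $K_1(z,p)$, the field $F$ is finitely generated over $K_1$. Let $n\geq1$ be its transcendence degree.

\emph{Step 1: the fields as fields of functions.} The point $(z,p)$ is generic over $K_1$ in the geometrically irreducible $k_1$-variety $Z_a\times_SP$. So $F_1$ is linearly disjoint from $K_1$ over $k_1$, and degrees and transcendence degrees may be computed over $k_1$.

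Choose a sheet of $Z$ over a point $\Delta_\lambda(t_*)\notin B$, and use $\Gamma g\psi(t)$ as the point of $P$. This embeds $k_1(z,p)$ into the meromorphic germs in $(t,\lambda)$, and for fixed $t$ the parameter $\lambda$ is a local coordinate on $Z_{a(t)}\times_SP$. Since $\psi^{-1}\psi'=A$, the derivation $\partial$ becomes $\partial/\partial t$.

Let $\xi\in\lfrak_0$, and replace $g$ by $g\exp\xi$. This does not change $\Delta_\lambda$, and it multiplies $f$ by $\chi(\psi(t)^{-1}\exp(\xi)\psi(t))$. This factor is an eigenvalue of $\exp(\pm\xi)$ in a fixed representation, so it is independent of $t$. Hence all elements of $F_1$ are invariant under $g\mapsto g\exp\xi$, and
\[
n\leq\dim X_2+\dim\gfrak/\lfrak_0 .
\]

\emph{Step 2: $n$ independent singularities.} Proposition \ref{disc} now gives $n$ intersection points $t_1(\lambda),\dots,t_n(\lambda)$ with independent differentials. After replacing $\Omega$ by a suitable relatively compact subdomain, this property and the connectedness of the cover persist for nearby $\lambda$.

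The map $(t,y,g)\mapsto(t,y,gc(t))$ is a submersion. So for a general nearby parameter $\lambda_0$, the $n$ intersection points are general points of $B$. By the choice of $f$, some branch of $f(t,\lambda)$ has a pole or a branch point at $t=t_i(\lambda)$. We may assume that the first non-holomorphic term of its Puiseux expansion has constant exponent and nonvanishing coefficient near $\lambda_0$.

Fix a base point $t_*\in\Omega\setminus\Delta_{\lambda_0}^{-1}(B)$ and a germ of $f$ at $(t_*,\lambda_0)$ which does not vanish there. Let $\Lambda$ be a small $n$-dimensional submanifold through $\lambda_0$ on which $t_1,\dots,t_n$ are coordinates.

\emph{Step 3: Taylor coefficients.} By connectedness, the germ of $f$ continues to a singular branch at $t_i(\lambda_0)$ along some path which meets $\Delta_{\lambda_0}^{-1}(B)$ only at its end. Take the path to be a real analytic immersion of $[0,1]$, and extend it holomorphically. Compose it with a conformal map from the unit disc onto a thin ellipse which contains $[0,1)$ and has $1$ on its boundary.

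We obtain a holomorphic map $\kappa_i$ from a neighbourhood of the closed unit disc to $\Omega$, with $\kappa_i(0)=t_*$, $\kappa_i(1)=t_i(\lambda_0)$ and $\kappa_i'(1)\neq0$. For $\lambda$ near $\lambda_0$, the function $f(\kappa_i(\zeta),\lambda)$ is holomorphic on a fixed disc of radius $>1$, slit radially from the point $r_i(\lambda)=\kappa_i^{-1}(t_i(\lambda))$ near $1$. It has an algebraic singularity at $r_i(\lambda)$.

By Darboux's method \cite[Theorem VI.4 and Lemma IX.2]{FS}, its $k$-th Taylor coefficient at $0$, divided by $f(t_*,\lambda)$, is
\begin{equation}\label{darboux}
e_i(\lambda)\,k^{\alpha_i}\,r_i(\lambda)^{-k}\,(1+o(1))\qquad(k\to\infty),
\end{equation}
uniformly for $\lambda\in\Lambda$. Here $\alpha_i\in\Qbb$, and $e_i$ is holomorphic and nowhere zero. By the chain rule, \eqref{darboux} is the value at $(t_*,\lambda)$ of an element
\[
u_{i,k}=\sum_{j\leq k}c_{ijk}\,\frac{\partial^jf}{f}\in F_1,\qquad c_{ijk}\in\Cbb .
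\]

\emph{Step 4: the degree.} The functions $\log r_i$ are coordinates on $\Lambda$. By \eqref{darboux}, suitable branches of $-\frac1k\log u_{i,k}(t_*,\cdot)$ converge to them uniformly. Adding multiples of $2\pi\sqrt{-1}/k$ to the values of these branches does not change the values of the $u_{i,k}$. So for large $k$, the map $u_k=(u_{1,k},\dots,u_{n,k})$ takes one value at $\geq ck^n$ points of $\{t_*\}\times\Lambda$, and is a local isomorphism on $\Lambda$ at each of them.

Fix one large $k'$, and shrink $\Lambda$ so that $u_{k'}(t_*,\cdot)$ is injective on it. This only changes $c$. For given $k$, let $u'\in F_1$ be a linear combination of the $u_{i,k'}$ which separates the points just found. These points persist, and remain separated by $u'$, when $t$ and the value of $u_k$ vary slightly. It follows that the $u_{i,k}$ are algebraically independent over $k_1$, and that $u'$ has degree $\geq ck^n$ over $k_1(u_k)$. Hence $[F:K_1(u_k)]\geq ck^n$.

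The element $\partial^jf/f$ is obtained by applying $(\partial+\partial f/f)^j$ to $1$. So the $u_{i,k}$ have degree $O(k)$ in suitable generators of $F$, and Lemma \ref{siu} gives $\sum_ih(u_{i,k})\geq c'k\,h_F$. On the other hand, Lemma \ref{bounded} gives
\[
h(u_{i,k})\leq h(f:\partial f:\dots:\partial^kf)\leq C\,h(z)=O(h_F)
\]
uniformly in $k$. This is a contradiction for large $k$.
\end{proof}

\subsection{Reduction to the non-degenerate case}\label{descent}

\begin{proof}[Proof of Theorem \ref{covers}]
Part (2) is case (P) of Proposition \ref{core}. For (1), choose a counterexample for which the pair $(\dim(X_2\times S),\deg\pi)$ is lexicographically minimal. Shrink $X_1$ and $X_2$ so that the branch divisor $B\neq0$ has no fibral components. By purity, $\pi$ is \'etale outside $B$.

We may shrink the $X_i$ further and pass to finite \'etale covers of $X_1$, $X_2$ and the $S_j$. The pullback of $Z$ then stays irreducible. Indeed, the component containing the lift of $\theta$ is finite \'etale over an open subset of $Z$ obtained by removing fibres, so it is again a counterexample, and it cannot have smaller degree. We show that we are in situation (R) and that $B$ is not degenerate. This contradicts Proposition \ref{core}.

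\emph{The connectedness condition.} The normalization of $X_2$ in $\Cbb(Z)$ is $X_2$ itself, since otherwise $Z$ would become reducible over an \'etale cover of an open subset of $X_2$. So the general fibre of $Z\to X_2$ is irreducible.

Now let $\dim S>0$. Take a dense open $U\subset X_1\times X_2$ over which $(T,B)$ is a topological fibre bundle. The homomorphism
\[
\pi_1((U\times S)\setminus B)\longrightarrow\pi_1(U)\times\Gamma
\]
is surjective, and its kernel is the image of $\pi_1(\Dcal\setminus B_{x,y})$. Suppose that this kernel is not transitive on the sheets. Then, over $U\times S$, the map $\pi$ factors through a nontrivial connected \'etale cover. After replacing the $\Gamma_j$ by subgroups of finite index, this cover comes from a cover of $U$, to which $(a,b)$ lifts.

By minimality of the dimension, that cover of $X_1\times X_2$ has only fibral ramification. So it splits after shrinking $X_1,X_2$ and passing to finite \'etale covers of them. Then $Z$ becomes reducible, which is a contradiction.

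\emph{Non-degeneracy.} Suppose that $B$ is the preimage of $B^\circ\subset T^\circ\times X_2'$, where $T^\circ=X_1\times S'$ and $V=X_2\times S''\to X_2'$ has fibres of positive dimension. Thus $T=T^\circ\times V$. Take a general point $x^\circ\in T^\circ$, and shrink $X_2$ so that $\{x^\circ\}\times V$ misses $B$. Let $V_1\to V$ be a connected finite \'etale cover which trivializes $\pi$ over $\{x^\circ\}\times V$. Let $X_2''$ be the normalization of $X_2'$ in $\Cbb(V_1)$, so that $V_1\to X_2''$ has connected general fibres.

Over a general point of $X_2''$, the complement of $B$ in $T^\circ\times V_1$ is the product of a connected open subset of $T^\circ$ with a fibre of $V_1\to X_2''$. The pulled-back cover is trivial on the slice through $x^\circ$, hence on every parallel slice. So it is trivial on the general fibres of $T^\circ\times V_1\to T^\circ\times X_2''$. Each component of $Z\times_VV_1$ is therefore birationally the pullback of a normal finite cover $Z'$ of $T^\circ\times X_2''$.

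By Lemma \ref{etale}, the given $K$-point of $Z$ lifts to one of these components. It thus gives a $K$-point of the corresponding $Z'$ over a split point of $X_1\times X_2''\times S'$. That component is finite \'etale over $Z$, so it is ramified along a divisor which dominates both $X_1$ and $X_2''$. Hence $Z'$ has non-fibral ramification. Since $\dim(X_2''\times S')<\dim(X_2\times S)$, this contradicts minimality.
\end{proof}

\section{Rigidity and Zariski closures of non-rigid loci}\label{sec-proofs}

We now prove the three theorems of the introduction.

\subsection{The trichotomy}

\begin{proof}[Proof of Theorem \ref{main}]
Cases (2) and (3) both exclude (1). They also exclude each other, by the argument of \cite[Theorem 1.1]{CHSZ}. A product through a very general point gives two commuting nontrivial connected normal subgroups of the algebraic monodromy group, so in case (2) this group is not $\Qbb$-simple.

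Assume that $\NRL(M)$ is Zariski dense. Products lift to finite \'etale covers, as in Lemma \ref{etale}. So we may replace $M$ by such a cover and use the notation of \S\ref{construct}. Let $Z\subset M$ be the Zariski closure of $z$ over $\Cbb$. It lies in no proper closed subvariety defined over $k_0$. So by Lemma \ref{sweep}(2),
\begin{equation}\label{enough}
\text{if a general point of $Z$ lies on a product in $M$, then case (2) holds.}
\end{equation}
For the same reason $Z$ meets the locus where $\Phi$ is quasi-finite. By \eqref{is-split}, $\Phi$ induces a dominant generically finite rational map $Z\dashrightarrow T$ which sends $z$ to a split point.

\emph{Step 1: inverting the period map.} Let $\overline Z$ be the normalization of $T$ in $\Cbb(Z)$. By Theorem \ref{covers}(1), it is \'etale over $T$ after shrinking $X_1$ and $X_2$. It is therefore dominated by a product of finite \'etale covers of $X_1$, $X_2$ and the $S_j$. Replace $T$ by such a product, taking $\overline Z$ itself if only one factor has positive dimension. By Lemma \ref{etale} we obtain a split point $\theta\in T(K)$ and a dominant generically finite rational map
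\[
\sigma:T\dashrightarrow Z,\qquad\sigma(\theta)=z.
\]

Let $B$ be the union of the prime divisors along which $\sigma$ is not defined as a map to $Z$. After shrinking $X_1$ and $X_2$, it has no fibral components. The closure $Z^*\subset T\times Z$ of the graph of $\sigma$ is birational to $T$.

The image of $Z^*$ in $T$ contains no generic point of $B$. Otherwise a local ring of $Z^*$ would dominate, hence equal, the discrete valuation ring of that point, and $\sigma$ would be defined there. So the image of $Z^*$ meets $B$ inside a closed nowhere dense subset $W\subset B$. The point $(\theta,z)\in Z^*(K)$ is integral. Hence $\theta$ meets $B$ only in $W$, and Theorem \ref{covers}(2) shows that $B$ is zero or degenerate.

\emph{Step 2: the product cases.} Suppose that $B\neq0$. Then $B$ is pulled back from $X_1\times X_2'\times S'$, and $X_2\times S''\to X_2'$ has fibres of positive dimension. Also $\dim(X_1\times S')>0$, since $B$ is not fibral. Over a general point of $X_2'$, the set $T\setminus B$ is the product of an open subset of $X_1\times S'$ with such a fibre, and $\sigma$ is defined on it outside codimension two. Lemma \ref{sweep}(1) and \eqref{enough} give case (2).

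The same conclusion holds if $B=0$ and at least two of the factors $X_1,X_2,S_j$ have positive dimension.

\emph{Step 3: the Shimura case.} In the remaining case $B=0$, and only one factor has positive dimension. This factor is not $X_i$, because $z\notin M(K_i)$. So $T=S=\overline Z$ is a Shimura variety with $\Qbb$-simple group, and $\sigma:S\dashrightarrow Z$ is birational and defined outside codimension two.

Suppose that $Z\neq M$. The variety $S$ is defined over $k_0$, being a finite \'etale cover of some $M_j$. Spread $\sigma$ out over a finitely generated $k_0$-algebra. This gives a smooth irreducible variety $\mathcal B$ and a rational map $\mathcal B\times S\dashrightarrow M$ which is defined outside codimension two and is generically finite on the general $S$-slice. It is dominant, since the closure of its image is defined over $k_0$ and contains $Z$. As $\dim M>\dim S$, Lemma \ref{sweep} gives case (2).

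Finally suppose that $Z=M$. Since $M$ is normal, the period map factors through a birational morphism $M\to S$ with inverse $\sigma$. This morphism is an isomorphism over the domain of $\sigma$. The monodromy groups of the two factors of a product in $S$ are commuting semisimple groups which are noncompact over $\Rbb$. So $S$ has rank $\geq2$, and we are in case (3).
\end{proof}

\begin{lemma}\label{consequences}
Let $M$ be Shimura in codimension one, and let $\Gamma_0\subset\Aut(\Dcal)$ be the image of $\pi_1(M)$. Then the period map $M\to\Gamma_0\bsh\Dcal$ is birational, and its image contains the complement of a closed subset of codimension $\geq2$. Every regular function on $M$ is constant.
\end{lemma}

\begin{proof}
Let $M'\to S=\Gamma\bsh\Dcal$ be as in the definition. Then $\pi_1(M')\to\Gamma$ is surjective, so $[\Gamma_0:\Gamma]\leq\deg(M'/M)$. On the other hand,
\[
[\Gamma_0:\Gamma]=\deg(M'\to\Gamma_0\bsh\Dcal)=\deg(M'/M)\cdot\deg(M\to\Gamma_0\bsh\Dcal).
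\]
This proves birationality. The assertion on the image holds because $S\to\Gamma_0\bsh\Dcal$ is finite and surjective.

The group of $S$ is $\Qbb$-simple and $\dim S\geq2$. So the Baily--Borel compactification of $S$ is a normal projective variety whose boundary has codimension $\geq2$ \cite{BB}. A regular function on $M'$ extends to it, and is therefore constant.
\end{proof}

\subsection{Simple monodromy}

\begin{proof}[Proof of Theorem \ref{simple}]
Case (2) of Theorem \ref{main} is excluded by $\Qbb$-simplicity, which proves the first assertion. For the converse, let $M'\to S$ be an isomorphism over $S\setminus W$, where $W$ has codimension $\geq2$. The Hecke translates of a product in $S$ are products in $S$. They are dense, because $\Gbf(\Qbb)^+$ is dense in $\Gbf(\Rbb)^+$.

(a) A product in $S$ which is not contained in $W$ lifts to a rational map $Y_1\times Y_2\dashrightarrow M'$. By properness, this map is defined outside a finite set. After shrinking $Y_1$ it is a product in $M'$.

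(b) Call a Hecke translate $Y=S_1\times S_2\to S$ \emph{bad for $W$} if the preimage of $W$ contains a prime divisor $E$ which dominates both factors. By Lemma \ref{sweep}(1), every other translate is generically covered by products in $S\setminus W$. So it suffices to show that the bad translates are not Zariski dense.

The weakly special closure of $E$ is $Y$. Indeed, by Goursat's lemma a proper weakly special subvariety of $Y$ which dominates both factors has codimension $\dim S_2\geq2$.

We argue by induction on $\dim W$, and may assume that $W$ is irreducible. If $W$ lies in a proper weakly special subvariety of $S$, then so does every bad $Y$. Otherwise $W$ has the full, $\Qbb$-simple, monodromy group. The divisor $E$ lies in a positive-dimensional component of $W\cap Y$ which is atypical, since $W$ has codimension $\geq2$. By the geometric Zilber--Pink theorem \cite[Theorem 6.1]{BKU}, the positive-dimensional atypical intersections of $W$ with weakly special subvarieties lie in a proper closed subset $W_1\subset W$. So every translate which is bad for $W$ is bad for $W_1$, and the induction applies.
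\end{proof}

\subsection{The structure of the closure}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $Z$ be an irreducible component of the Zariski closure of $\NRL(M)$. The products contained in $Z$ are Zariski dense in $Z$. Those which meet the smooth locus of $Z$ lift to the normalization $Z^{\rm n}$. The period map of $Z^{\rm n}$ is quasi-finite, so $Z^{\rm n}$ is in case (2) or (3) of Theorem \ref{main}. The last assertion follows from Lemma \ref{consequences}.
\end{proof}

\section{Examples and applications}\label{sec-examples}

Let $\mathcal M$ be a smooth connected separated Deligne--Mumford stack with quasi-projective coarse space, carrying a polarized $\Zbb$-VHS $\mathbb V$. Take a connected finite \'etale cover which trivializes $\mathbb V/3\mathbb V$, and let $M$ be its coarse space. By Minkowski's lemma the stabilizers on this cover act trivially on $\mathbb V$. So $\mathbb V$ descends to the normal variety $M$. Products in $\mathcal M$ give products in $M$ after finite \'etale covers of the curves. Hence generic rigidity for $M$ implies generic rigidity for $\mathcal M$.

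\begin{proof}[Proof of Corollary \ref{applications}]
In each case the monodromy is $\Qbb$-simple and the period map is generically finite. By Theorem \ref{simple}, it suffices to check that one of the conclusions of Lemma \ref{consequences} fails. In case (1) this is the hypothesis.

(2) For cubic surfaces we use the period map to a ball quotient constructed in \cite{ACT}. In all other cases we use the primitive middle cohomology. Its period map is generically finite by the infinitesimal Torelli theorem \cite{Gri}, and its algebraic monodromy group is the full symplectic or special orthogonal group \cite{Bea}. The coarse moduli space is affine, being a quotient of the complement of the discriminant hypersurface. So $M$ has nonconstant regular functions.

(3) The period map is an open immersion into an orthogonal Shimura variety of dimension $19$. Its image omits the divisors orthogonal to the $(-2)$-classes \cite[Chapter 6]{Huy}.

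(4) The algebraic monodromy group is $\mathrm{Sp}_{2g}$. For $g\geq4$ the period map is not dominant. For $g=3$, the group $\Gamma_0$ is the principal congruence subgroup of level $3$, and $M\to\Gamma_0\bsh\Dcal$ has degree two \cite{OS}.
\end{proof}

\end{document}
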